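\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Smooth Extremal Metrics for Shortest Closed Geodesics\\ on Surfaces and 2-dimensional Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The length of the shortest closed geodesic of a closed surface is bounded in terms of the area. In this paper, we determine all smooth metrics which are locally extremal for this bound. They are the Zoll spheres, the round projective plane and the flat hexagonal torus. The same classification holds for the systole. In particular, on the sphere and on every surface of negative Euler characteristic, no smooth metric attains the optimal constant. We also show that a real-analytic extremal metric on an orientable 2-orbifold with cone points is flat.
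\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $M$ be a closed connected surface with a smooth Riemannian metric $g$. Denote by $A(g)$ the area, by $\ell(g)$ the length of the shortest non-trivial closed geodesic and, if $M\ne S^2$, by $\sys(g)\ge\ell(g)$ the length of the shortest non-contractible loop. The ratio $\sys^2/A$ is bounded from above \cite{Gr83}, and its supremum is known on three surfaces. Loewner showed that on the torus it is attained by the flat hexagonal metric, and Pu \cite{Pu52} that on the projective plane it is attained by the round metric. On the Klein bottle, Bavard \cite{Ba86} found an extremal metric which is singular along a curve. For surfaces of negative Euler characteristic, the regularity of extremal metrics has been studied since the work of Gromov \cite{Gr83} and Calabi \cite{Ca96}. Calabi's candidates have singularities, and so do the extremals among non-positively curved metrics, by Katz and Sabourau \cite{KS21}. Within a fixed conformal class the problem is Zwiebach's minimal area problem \cite{Zw91}. To our knowledge, it was not known in either problem that singularities must always occur.

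On the sphere, Croke \cite{Cr88} proved that $\ell^2/A$ is bounded, and Rotman \cite{Ro06} lowered the bound to $32$. Calabi and Croke conjectured that the supremum is $2\sqrt3$. This is the value on the flat orbifold $S^2_{3,3,3}$, and it is approached by smooth spheres. Chen \cite{Ch24}, who bounded $\ell$ by the diameter on 2-orbifolds, records the conjecture that the bound is achieved only by orbifolds. A metric is \textit{Zoll} if all its geodesics are closed with the same minimal period, and Zoll spheres have $\ell^2/A=\pi$. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS18} proved that they are local maximizers. For contact forms, \'Alvarez Paiva and Balacheff \cite{APB14} proved conversely that local maximizers are Zoll. Their perturbations are localized in the unit tangent bundle, so they leave the class of Riemannian metrics. The Riemannian converse, on all surfaces, is the subject of this paper. Local maximizers are always understood in the $C^\infty$ topology.

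\begin{theorem}\label{thm:main}
A smooth Riemannian metric on a closed connected surface $M$ is a local maximizer of $\ell^2/A$ if and only if it is a Zoll sphere, a round projective plane or a flat hexagonal torus. If $M\ne S^2$, the same holds for $\sys^2/A$.
\end{theorem}

The main step uses only conformal deformations.

\begin{theorem}\label{thm:conformal}
Let $g$ be a smooth metric on $M$ which is neither Zoll nor flat. Then there is $\psi\in C^\infty(M)$ such that
\[
\int_M\psi\,dA<0\qquad\text{and}\qquad \ell(e^{2t\psi}g)\ge\ell(g)\quad\text{for all small }t>0 .
\]
If $M\ne S^2$, the same holds with $\sys$ in place of $\ell$.
\end{theorem}

\begin{corollary}\label{cor:singular}
If $M$ is neither the torus nor the projective plane, then no smooth metric attains the supremum of $\ell^2/A$, nor (for $M\neq S^2$) that of $\sys^2/A$. If $\chi(M)<0$, this remains true within every conformal class.
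\end{corollary}

Thus Croke's inequality with its optimal constant is strict on every smooth sphere. We do not determine that constant, and the Calabi--Croke conjecture on its value remains open. For orbifolds we prove the following, under the additional assumption of analyticity.

\begin{theorem}\label{thm:orbifold}
Let $\mathcal O$ be a compact connected orientable 2-orbifold with at least one cone point. If a real-analytic metric on $\mathcal O$ is a local maximizer of $\ell^2/A$ among the smooth metrics in its conformal class, then it is flat. In particular $\mathcal O$ is one of $S^2_{3,3,3}$, $S^2_{2,4,4}$, $S^2_{2,3,6}$ and $S^2_{2,2,2,2}$.
\end{theorem}

The difficulty is that a change of the metric near a point affects all geodesics through that point. The idea of the proof is the following. If no conformal factor lengthens all shortest geodesics while decreasing the area, then these geodesics carry an invariant measure whose projection is the area. This kind of criterion is well known, see Bavard \cite{Ba92} and Ambrozio and Montezuma \cite{AM18}. We show that, outside the support of such a measure, its Hilbert transform along the tangent circles is a smooth first integral of the geodesic flow, strictly monotone on each tangent circle. This excludes both conjugate points and entropy outside the support, and leaves only Zoll and flat metrics.

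The Fourier analysis on tangent circles is due to Guillemin and Kazhdan \cite{GK80}, and the use of the Hilbert transform to Pestov and Uhlmann \cite{PU05}. Our wavefront set argument follows Bohr, Lefeuvre and Paternain \cite{BLP23}. Flaminio \cite{Fl92} showed that in positive curvature an even invariant measure is determined by its projection, and measures with uniform projection were recently studied with related methods by Han \cite{Ha26}.

A second issue is that $\ell$, unlike $\sys$, is not continuous in the metric. A deformation can create new closed geodesics, and the first variation alone does not control their length. We show that this danger is confined to finitely many curves, and we keep the conformal factor constant near them.

In Section \ref{sec:preliminaries}, we fix notation and recall known results. In Section \ref{sec:measures}, we study invariant measures with uniform projection. In Section \ref{sec:shortest}, we sort the shortest closed geodesics into three types and construct sweepouts through the unstable ones, leaving one lemma to the Appendix. In Section \ref{sec:deforms}, we prove Theorem \ref{thm:conformal}. In Section \ref{sec:proof}, we prove the remaining statements.

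\section{Preliminaries}
\label{sec:preliminaries}

\subsection{The Unit Tangent Bundle}

Let $\mathcal O$ be a compact connected oriented Riemannian 2-orbifold, possibly a surface. Its singular points are cone points, so the unit tangent bundle $S\mathcal O$ is a closed connected 3-manifold. Closed geodesics of $\mathcal O$ are the periodic orbits of the geodesic flow $\phi_t$. Let $\rho_\theta$ be the rotation of unit vectors by the angle $\theta$. Both flows preserve the normalized Liouville measure $m$, and we use $m$ to identify measures with distributions.

Let $X$ and $V$ be the generators of $\phi_t$ and $\rho_\theta$, and let $K$ be the curvature. With $H=[V,X]$, the fields $X,H,V$ form a frame, and
\begin{equation}\label{eq:structure}
[V,H]=-X,\qquad [X,H]=KV .
\end{equation}
Every distribution $u$ on $S\mathcal O$ has a Fourier expansion $u=\sum_{k\in\mathbb Z}u_k$, where $Vu_k=iku_k$. We say that $u_k$ has \textit{weight} $k$. By \eqref{eq:structure}, the operator $\frac12(X\mp iH)$ changes the weight by $\pm1$. Hence $Xu_k$ only has components of weights $k-1$ and $k+1$.

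We will use the following classical facts, for which see also \cite{Pa99}.

(i) (Hopf \cite{Ho48}) If $\mathcal O$ has no conjugate points, then $\chi(\mathcal O)\le0$, with equality only if $\mathcal O$ is flat. The proof integrates the Riccati equation over $S\mathcal O$ and applies to orbifolds without change.

(ii) (Dinaburg \cite{Di71}) If $\chi(\mathcal O)<0$, then $\phi_t$ has positive topological entropy. For an orbifold, one passes to a finite cover by a surface.

(iii) (Ruelle \cite{Ru78}) An ergodic measure whose Lyapunov exponents all vanish has zero entropy. By the variational principle, the topological entropy is the supremum of the entropies of ergodic measures.

\subsection{Sweepouts and Curve Shortening}

A \textit{sweepout} of a closed surface $M$ is a family of mod 2 cycles $\Sigma_r=\partial D_r$, $r\in[-1,1]$, where the sets $D_r$ vary continuously in $L^1$ from $\emptyset$ to $M$. We also require that the mass of $\Sigma_r$ in balls of radius $\epsilon$ tends to zero uniformly as $\epsilon\to0$. The infimum over all sweepouts of the largest mass is the first width of $M$. It is positive, and by Chodosh and Mantoulidis \cite{CM23} it is a sum of lengths of closed geodesics (compare Calabi and Cao \cite{CC92}). We only need the following consequence.

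\begin{thm}[\cite{CM23}]\label{thm:width}
Every sweepout of $(M,g)$ satisfies $\sup_r\operatorname{Mass}(\Sigma_r)\ge\ell(g)$.
\end{thm}

\begin{thm}[Grayson \cite{Gra89}]\label{thm:grayson}
Under the curve shortening flow, a smooth two-sided simple closed curve on $M$ either shrinks to a point in finite time, or converges along a sequence of times to a closed geodesic.
\end{thm}

Length does not increase along this flow. By the maximum principle, a curve which is disjoint from a closed geodesic remains disjoint from it.

\section{Invariant Measures with Uniform Projection}
\label{sec:measures}

\begin{defn}
A probability measure on the unit tangent bundle is \textit{uniform} if it is invariant under the geodesic flow and under $v\mapsto-v$, and its projection is the normalized area measure.
\end{defn}

\subsection{A First Integral Outside the Support}

\begin{lem}\label{lem:integral}
Let $\mu$ be a uniform measure on $S\mathcal O$, and let $\Omega=S\mathcal O\setminus\supp\mu$. There is a smooth real function $F$ on $\Omega$ such that
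\[
XF=0\qquad\text{and}\qquad VF\ge\tfrac12 .
\]
\end{lem}

\begin{proof}
Write $\mu=\sum u_k$. The average of the measures $(\rho_\theta)_*\mu$ is rotation invariant and projects to the area, so it equals $m$. Since $u_k$ is the average of $e^{ik\theta}(\rho_\theta)_*\mu$, it is a function with $|u_k|\le1$, and $u_0=1$. Invariance under $\rho_\pi$ gives $u_k=0$ for odd $k$. Therefore
\[
\mu=1+u+\bar u,\qquad\text{where}\quad u=\sum_{k\ge2}u_k .
\]
We have $Xu+X\bar u=X\mu=0$. The first term has only positive weights and the second has only negative weights. Hence $Xu=0$.

We claim that every covector $\xi$ in the wavefront set $\WF(u)$ satisfies $\xi(V)>0$. Take local coordinates $(x,\theta)$ with $V=\partial_\theta$. Then $u=\sum_{k\ge2}a_k(x)e^{ik\theta}$ with $|a_k|\le1$. For cutoff functions $\alpha(x)$ and $\beta(\theta)$, the Fourier transform of $\alpha\beta u$ at $(\eta,\tau)$ is bounded by $C\sum_{k\ge2}|\hat\beta(\tau-k)|$. This decays rapidly as $\tau\to-\infty$, uniformly in $\eta$. So $\xi(V)\ge0$ on $\WF(u)$.

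Since $Xu=0$, the set $\WF(u)$ is invariant under the flow and contained in $\{\xi(X)=0\}$. Let $\xi\in\WF(u)$ and $\xi_t=\xi\circ d\phi_{-t}$. The function $y(t)=\xi_t(V)$ is non-negative, and $y'(0)=\xi([X,V])=-\xi(H)$. If $y(0)=0$, then $y'(0)=0$, so $\xi$ vanishes on $X$, $H$ and $V$. This is impossible, and the claim follows.

By conjugation, $\xi(V)<0$ on $\WF(\bar u)$. On $\Omega$ we have $u=-1-\bar u$, so the two wavefront sets agree over $\Omega$. They are therefore empty there, and $u$ is smooth on $\Omega$.

Set $F=-2\operatorname{Im}u$. Then $XF=0$ and $VF=-\sum_k|k|u_k$. Let $f\ge0$ be smooth with compact support in $\Omega$. Away from $\theta=0$, the distribution $\sum_k|k|e^{ik\theta}$ on the circle equals $-1/(2\sin^2(\theta/2))$. Hence, for every $v\notin\supp f$,
\[
-\sum_k|k|f_k(v)=\frac1{2\pi}\int_0^{2\pi}\frac{f(\rho_\theta v)}{2\sin^2(\theta/2)}\,d\theta\ \ge\ \frac12f_0(v).
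\]
This applies to all $v\in\supp\mu$. Since $f_0$ is constant on each tangent circle, we get
\[
\int (VF)f\,dm=-\int\sum_k|k|f_k\,d\mu\ \ge\ \frac12\int f_0\,d\mu=\frac12\int f\,dm .
\]
Thus $VF\ge\frac12$ on $\Omega$.
\end{proof}

For example, on a flat torus let $\mu$ be carried by the directions $\theta=0$ and $\theta=\pi$. Then $F=-\cot\theta$.

\subsection{Measures Carried by Closed Geodesics}

\begin{thm}\label{thm:rigid}
Let $\mu$ be a uniform measure on $S\mathcal O$. Suppose that for some $T>0$ the map $\phi_T$ is the identity on $\supp\mu$. Then either $\supp\mu=S\mathcal O$, or $\mathcal O$ is flat.
\end{thm}

\begin{proof}
Let $\Omega$ and $F$ be as in Lemma \ref{lem:integral}. The set $\Omega$ is invariant under the flow. By \eqref{eq:structure} and $XF=0$,
\[
X(VF)=-HF,\qquad X(HF)=K\,VF .
\]
So along every geodesic in $\Omega$, the function $VF$ is a positive solution of the Jacobi equation $y''+Ky=0$ on all of $\mathbb R$. By Sturm's separation theorem, such a geodesic has no conjugate points.

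Let $\mathcal C\subset S\mathcal O$ be the open set of vectors whose geodesic contains a pair of conjugate points. We have shown that $\mathcal C\subset\supp\mu$. Hence $\phi_T$ is the identity on $\mathcal C$, and by continuity both $\phi_T$ and $d\phi_T$ are the identity on the closure of $\mathcal C$. Along a geodesic in this closure, a Jacobi field which vanishes at time $0$ vanishes again at time $T$. So $\mathcal C$ is also closed. If it is non-empty, then $\supp\mu=S\mathcal O$.

Suppose that $\mathcal C$ is empty. By Hopf's theorem, either $\mathcal O$ is flat or $\chi(\mathcal O)<0$. By Dinaburg's theorem, it now suffices to show that every ergodic measure $\nu$ has zero entropy. This is clear if $\nu$ is carried by $\supp\mu$, where the flow is periodic. Otherwise $\nu(\Omega)=1$. On $\Omega$, the contact form of $S\mathcal O$ and the form $dF$ are continuous, invariant and linearly independent. By Poincar\'e recurrence, at $\nu$-almost every point all non-zero covectors in their span have Lyapunov exponent zero. So two of the three exponents vanish. The flow preserves volume, so the third vanishes as well, and $\nu$ has zero entropy.
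\end{proof}

\begin{cor}\label{cor:psi}
Let $\mathcal O$ be as above, or a closed connected non-orientable surface, and assume that it is not flat. Let $Z\ne S\mathcal O$ be a non-empty compact set, invariant under the flow and under $v\mapsto-v$, on which $\phi_L$ is the identity for some $L>0$. Then there is a smooth function $\psi$ on $\mathcal O$ such that
\begin{equation}\label{eq:psi}
\int\psi\,dA<0\qquad\text{and}\qquad\int_\gamma\psi\,ds>0\quad\text{for every closed geodesic }\gamma\text{ in }Z .
\end{equation}
\end{cor}

\begin{proof}
By Theorem \ref{thm:rigid}, no uniform measure is carried by $Z$. In the non-orientable case, we apply the theorem with $T=2L$ to the symmetric lift of the measure to the orientation cover.

Consider the probability measures on $Z$ which are invariant under the flow and under $v\mapsto-v$. Their projections form a weak-$*$ compact convex set. It contains the normalized arclength of each geodesic in $Z$, and it does not contain the normalized area. By the Hahn--Banach theorem, a continuous function strictly separates the normalized area from this set. We add a constant and approximate uniformly by a smooth function.
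\end{proof}

\section{Shortest Closed Geodesics}
\label{sec:shortest}

In this section, $(M,g)$ is a smooth closed surface and $L=\ell(g)$. A \textit{shortest} closed geodesic is one of length $L$. It is necessarily prime.

\subsection{Three Types}

\begin{defn}
A closed geodesic is \textit{minimizing} if no closed curve $C^1$-close to it is shorter. It is \textit{unstable} if its second variation of length is negative in some direction. A shortest closed geodesic which is neither is \textit{exceptional}.
\end{defn}

Since $\sys\ge\ell$, a non-contractible shortest closed geodesic is minimizing. So unstable and exceptional shortest closed geodesics are contractible, and in particular two-sided.

\begin{lem}\label{lem:finite}
There are only finitely many geometrically distinct exceptional geodesics.
\end{lem}

\begin{proof}
Otherwise, a sequence of distinct exceptional geodesics converges smoothly to a two-sided closed geodesic $\gamma$ with non-negative second variation. We apply Lemma \ref{lem:reduction} to $\gamma$. Three members of the sequence are then graphs $w_{y_1},w_{y_2},w_{y_3}$ with $y_1<y_2<y_3$ and $S(y_i)=L$. If $S$ took a value below $L$ on $[y_1,y_3]$, its minimum on this interval would give a closed geodesic shorter than $L$. So $S\ge L$ on $[y_1,y_3]$. Every curve $C^1$-close to the middle geodesic has length at least $S(y)$ for some $y$ in this interval. The middle geodesic is therefore minimizing, a contradiction.
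\end{proof}

\subsection{Sweepouts Through Unstable Geodesics}

The sweepout in the next proof goes back to Croke \cite{Cr88} and Calabi and Cao \cite{CC92}.

\begin{lem}\label{lem:descent}
Let $\gamma$ be an unstable shortest closed geodesic, and let $\psi\in C^\infty(M)$ satisfy $\int_\gamma\psi\,ds>0$. Then $\ell(e^{-2\sigma\psi}g)<L$ for all small $\sigma>0$.
\end{lem}

\begin{proof}
The geodesic $\gamma$ has finitely many self-intersection points, and its branches cross transversally at each of them. Call the components of $M\setminus\gamma$ \textit{faces}. Since $\gamma$ is contractible, it bounds mod 2. So the faces can be colored black and white in such a way that the two sides of each arc of $\gamma$ have different colors. The black faces have total perimeter $L$, and so do the white faces.

Let $P$ be the completion of a face in its path metric. It is a compact surface with corners. Let $c_0$ be one of its boundary components. We construct a homotopy $c_r$ in $P$, for $r\in[0,1]$, from $c_0$ to a point, with
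\begin{equation}\label{eq:shorter}
\Length(c_r)<\Length(c_0)\le L\qquad\text{for }r>0 .
\end{equation}
If $\gamma$ is simple, we first push $c_0$ into the face along the first eigenfunction of the Jacobi operator. This function is positive and its eigenvalue is negative, so the length decreases. If $\gamma$ is not simple, then $c_0$ has at least one corner, and all its interior angles are less than $\pi$. We cut the corners by growing geodesic chords, which decreases the length. We then smooth the curve and push it into the interior, by an amount small enough to keep \eqref{eq:shorter}.

In both cases we reach a smooth two-sided simple closed curve in the open face, and we continue with the curve shortening flow. The curve stays disjoint from $\gamma$. No closed geodesic is shorter than $L$, so by Theorem \ref{thm:grayson} it shrinks to a point. This completes the homotopy. It follows that $P$ is a disc, and that the homotopy covers it with degree one. By construction, the arclength measure of $c_r$ is weakly continuous in $r$.

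Let $\Sigma_r$ be the mod 2 sum of the curves $c_{|r|}$ over the black faces for $r\le0$, and over the white faces for $r\ge0$. Let $\nu_r$ be the sum of the arclength measures of these curves. Then $\nu_r$ is weakly continuous, $\nu_0$ is the arclength of $\gamma$, and $\nu_r(M)<L$ for $r\ne0$. The $\nu_r$ form a compact family of measures without atoms, so mass does not concentrate. Each face is covered once, so $\Sigma_r$ is a sweepout. Its mass in the metric $e^{-2\sigma\psi}g$ is at most
\[
\int e^{-\sigma\psi}d\nu_r=\nu_r(M)-\sigma\int\psi\,d\nu_r+O(\sigma^2).
\]
For $r$ near $0$, the integral $\int\psi\,d\nu_r$ has a positive lower bound. For all other $r$, the number $L-\nu_r(M)$ has a positive lower bound. So the largest mass is less than $L$ for small $\sigma>0$, and Theorem \ref{thm:width} finishes the proof.
\end{proof}

\section{Deformation Results}
\label{sec:deforms}

In this section we prove Theorem \ref{thm:conformal}. Let $g$ be neither Zoll nor flat, and write $g_t=e^{2t\psi}g$ once $\psi$ has been chosen. Since $e^x\ge1+x$, every closed curve $c$ satisfies
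\begin{equation}\label{eq:convex}
\Length_{g_t}(c)\ge\Length_g(c)+t\int_c\psi\,ds .
\end{equation}
We also use the following compactness. If $t_j\to t$, then any sequence of closed $g_{t_j}$-geodesics of bounded length has a subsequence which converges smoothly to a non-trivial closed $g_t$-geodesic. In particular, $t\mapsto\ell(g_t)$ is lower semicontinuous.

\subsection{The Systole}

\begin{proof}[Proof of Theorem \ref{thm:conformal} for $\sys$]
Let $L=\sys(g)$, and let $Z$ be the set of unit vectors tangent to non-contractible closed geodesics of length $L$. These geodesics are prime and $g$ is not Zoll, so $Z\ne SM$. Take $\psi$ from Corollary \ref{cor:psi}.

Suppose that $\sys(g_{t_j})<L$ for a sequence $t_j\searrow0$. Up to a subsequence, shortest non-contractible loops $\gamma_j$ of $g_{t_j}$ converge to a geodesic in $Z$. So $\int_{\gamma_j}\psi\,ds>0$ for large $j$. Also $\Length_g(\gamma_j)\ge L$, because $\gamma_j$ is non-contractible. This contradicts \eqref{eq:convex}.
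\end{proof}

\subsection{The Shortest Closed Geodesic}

\begin{proof}[Proof of Theorem \ref{thm:conformal} for $\ell$]
Let $L=\ell(g)$, and let $Z\ne SM$ be the fixed point set of $\phi_L$. Take $\psi_0$ from Corollary \ref{cor:psi}, and let $a=\max\psi_0>0$. By Lemma \ref{lem:finite}, the union of the exceptional geodesics is a compact set of zero area. Choose a smooth function $\beta:M\to[0,1]$ which equals $1$ near this set and whose support has small area. Set
\[
\psi=(1-\beta)\psi_0+\beta a .
\]
Then $\psi\ge\psi_0$, and \eqref{eq:psi} holds for $\psi$ if the area of $\supp\beta$ is small enough. Moreover $\psi\equiv a$ near every exceptional geodesic.

We claim that there is $t_0>0$ with the following property. If $0<t\le t_0$, then every closed $g_t$-geodesic of length less than $L$ is unstable, and $\psi$ has positive integral along it with respect to $g_t$.

Indeed, consider such geodesics $\gamma_j$ with $t_j\to0$. Up to a subsequence, they converge to a shortest closed geodesic $\gamma$ of $g$. By \eqref{eq:psi}, the integrals of $\psi$ along $\gamma_j$ are positive for large $j$, both for $g$ and for $g_{t_j}$. There are three cases.

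(i) If $\gamma$ is minimizing, then $\Length_g(\gamma_j)\ge L$ for large $j$. This contradicts \eqref{eq:convex}.

(ii) If $\gamma$ is exceptional, then for large $j$ the curve $\gamma_j$ lies in an open set where $g_{t_j}=e^{2t_ja}g$. So it is a closed $g$-geodesic of $g$-length less than $L$, which is impossible.

(iii) If $\gamma$ is unstable, then so is $\gamma_j$ for large $j$.

This proves the claim. By lower semicontinuity, $\ell(g_t)$ attains its minimum over $[0,t_0]$ at some $t_1$. Suppose that this minimum is less than $L$. Then $t_1>0$. By the claim, Lemma \ref{lem:descent} applies to the metric $g_{t_1}$ and any of its shortest closed geodesics. It gives $\ell(g_{t_1-\sigma})<\ell(g_{t_1})$ for small $\sigma>0$, contradicting the choice of $t_1$. Therefore $\ell(g_t)\ge L$ on $[0,t_0]$.
\end{proof}

\section{Proof of Theorem}
\label{sec:proof}

We can now prove the classification.

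\begin{theorem*}
A smooth Riemannian metric on a closed connected surface $M$ is a local maximizer of $\ell^2/A$ if and only if it is a Zoll sphere, a round projective plane or a flat hexagonal torus. If $M\ne S^2$, the same holds for $\sys^2/A$.
\end{theorem*}

\begin{proof}
Zoll spheres are local maximizers by \cite{ABHS18}. The round projective plane and the flat hexagonal torus maximize $\sys^2/A$ by the theorems of Pu and Loewner \cite{Pu52}. They also maximize $\ell^2/A$, since $\ell\le\sys$ with equality for these two metrics.

Conversely, let $g$ be a local maximizer of either ratio. The derivative of $A(e^{2t\psi}g)$ at $t=0$ is $2\int\psi\,dA$. So by Theorem \ref{thm:conformal}, $g$ is Zoll or flat.

If $g$ is Zoll, every geodesic has a conjugate point after one period. The universal cover is then compact, and $M$ is a sphere or a projective plane. A metric on the projective plane all of whose geodesics are closed is round \cite{Pr09}.

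A flat torus is homothetic to $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ with $|\tau|\ge1$ and $|\operatorname{Re}\tau|\le\frac12$. Both ratios equal $1/\operatorname{Im}\tau$. The only local maxima of this function on this region are its two corners, which give the hexagonal torus.

It remains to exclude flat Klein bottles. Such a surface is the quotient of $\mathbb R^2$ by $(x,y)\mapsto(x+a,-y)$ and $(x,y)\mapsto(x,y+b)$. It has area $ab$, and $\ell=\sys=\min(a,b)$. If $a\ne b$, we decrease the larger of the two. If $a=b$, the shortest closed geodesics are the vertical circles and the two horizontal circles $y=0$ and $y=b/2$. Let $\beta\ge0$ be a non-zero smooth even $b$-periodic function which vanishes near $\frac b2\mathbb Z$, and set
\[
g_t=(1-t\beta(y))\,dx^2+dy^2 .
\]
Closed curves near a vertical circle have length at least $b$, and near the two horizontal circles the metric is unchanged. By compactness, $\sys(g_t)\ge\ell(g_t)\ge b$ for small $t>0$. The area decreases, so $g$ is not a local maximizer.
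\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:singular}]
By Theorem \ref{thm:main}, a smooth maximizer could only be a Zoll sphere. These have $\ell^2/A=\pi$, while the supremum on the sphere is at least $2\sqrt3>\pi$, see \cite{Cr88,ABHS18}. If $\chi(M)<0$, no metric on $M$ is Zoll or flat, so the second statement follows from Theorem \ref{thm:conformal}.
\end{proof}

On an orbifold, the faces in Lemma \ref{lem:descent} may contain cone points, and that proof does not apply. Analyticity replaces all of Section \ref{sec:shortest}.

\begin{proof}[Proof of Theorem \ref{thm:orbifold}]
Let $g$ be real-analytic and not flat. Let $L=\ell(g)$, and let $Z$ be the fixed point set of $\phi_L$.

We first show that $Z\ne S\mathcal O$. Otherwise the flow is a free circle action, and every geodesic has a conjugate point at distance $L$. Then $\mathcal O$ is not covered by a plane, so $\chi(\mathcal O)>0$. If $\mathcal O=S^2/G$, the group $\pi_1(S\mathcal O)$ has order $2|G|$. If $\mathcal O$ is a spindle $S^2_{p,q}$, where $q=1$ is allowed, it has order $p+q$, see \cite{La20}. Since there is a cone point, the order is finite and at least $3$. The space of orbits is a closed symplectic surface with finite fundamental group, hence a sphere. So $\pi_1(S\mathcal O)$ is generated by the class $c$ of an orbit. The map $\rho_\pi$ is isotopic to the identity and sends each orbit to an orbit traversed backwards. Thus $c=c^{-1}$ and the order is at most $2$, a contradiction.

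Take $\psi$ from Corollary \ref{cor:psi}, and let $g_t=e^{2t\psi}g$. It suffices to prove that $\ell(g_t)\ge L$ for small $t>0$. Otherwise, there are closed $g_{t_j}$-geodesics $\gamma_j$ of length less than $L$, with $t_j\searrow0$, which converge to a geodesic $\gamma$ in $Z$. Divide $\gamma$ into $N$ short arcs of equal length, each represented in an orbifold chart, and let $\mathbf x^0$ be the tuple of division points. For $\mathbf x=(x_i)_{i\in\mathbb Z/N}$ near $\mathbf x^0$, set
\[
E_t(\mathbf x)=N\sum_i d_{g_t}(x_i,x_{i+1})^2 ,
\]
where the $i$-th distance is measured in the $i$-th chart, using the changes of charts along $\gamma$. This function is smooth in $(t,\mathbf x)$, and $E_0$ is analytic.

The geodesic $\gamma_j$ gives a critical point $\mathbf x^j$ of $E_{t_j}$ with value less than $L^2$, and $\mathbf x^j\to\mathbf x^0$. Hence $|dE_0(\mathbf x^j)|=O(t_j)$. By the \L ojasiewicz inequality \cite{Lo65}, we have $|E_0-L^2|^{\vartheta}\le C|dE_0|$ near $\mathbf x^0$ for some $\vartheta\in(0,1)$. So $E_0(\mathbf x^j)=L^2+o(t_j)$, and
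\[
E_{t_j}(\mathbf x^j)=L^2+2Lt_j\int_\gamma\psi\,ds+o(t_j)>L^2
\]
for large $j$, a contradiction. Thus $g$ is not a local maximizer. The four orbifolds in the statement are the compact orientable flat 2-orbifolds with cone points.
\end{proof}

\appendix

\section{Length Near a Stable Closed Geodesic}

Let $\gamma$ be a two-sided closed geodesic of length $L$ on a surface, with non-negative second variation. In Fermi coordinates on an immersed annulus around $\gamma$, the metric is $J(s,z)^2ds^2+dz^2$. The closed curves $C^1$-close to $\gamma$ are the graphs of small functions $w$ on $\mathbb R/L\mathbb Z$, and their length is
\[
\mathcal L(w)=\int_0^L\sqrt{J(s,w)^2+w'^2}\,ds .
\]
Let $\varphi$ be the first periodic eigenfunction of $-\partial_s^2-K$, normalized in $L^2$. The following is a standard Lyapunov--Schmidt reduction.

\begin{lem}\label{lem:reduction}
There are an open $C^1$-ball $B$ around $0$ and a smooth family $w_y\in B$, for $|y|<\epsilon$, with the following properties.

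(i) The function $w_y$ is the minimum and the only critical point of the restriction of $\mathcal L$ to $B_y=\{w\in B:\langle w,\varphi\rangle=y\}$.

(ii) The graph of $w_y$ is a geodesic if and only if $y$ is a critical point of $S(y)=\mathcal L(w_y)$.
\end{lem}

\begin{proof}
The Hessian of $\mathcal L$ at $0$ is $Q(f)=\int(f'^2-Kf^2)\,ds$. The first eigenvalue is simple and non-negative, so $Q(f)\ge c\|f\|_{H^1}^2$ for $f\perp\varphi$ and some $c>0$. The Hessian at $w$ differs from $Q$ by $o(1)\|f\|_{H^1}^2$ as $\|w\|_{C^1}\to0$. So if $B$ is small, $\mathcal L$ is strictly convex on each $B_y$.

The Jacobi operator is invertible on $\varphi^\perp$. By the implicit function theorem in $C^2$, there is a smooth family $w_y\in B_y$ with $w_0=0$ such that the $L^2$-gradient of $\mathcal L$ at $w_y$ is a multiple $\kappa(y)\varphi$. Strict convexity gives (i). Finally $S'(y)=\kappa(y)\langle\varphi,\partial_yw_y\rangle=\kappa(y)$, which gives (ii).
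\end{proof}

\end{document}
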